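\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\co{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}_p}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cov}[1]{\langle #1\rangle}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Strictly commutative orientations and topological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Witten genus refines to a map of $E_\infty$ ring spectra from string
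bordism to topological modular forms. We show that it has no analogue
for the Behrens--Lawson spectra of topological automorphic forms of
height $n\geq 3$. At no prime and no level does such a spectrum receive
an $E_\infty$ map, or even an $H_\infty$ map, from $MO\cov N$ or
$MU\cov N$ for any $N$. The same holds at height $2$ when the Shimura
curve is compact.

We adapt the Hopkins--Lawson filtration of $MU$ to the connective covers
and find the obstruction at stage $p$. A lift to that stage produces
infinitely many nonzero automorphic forms satisfying a distribution
relation, and an archimedean estimate shows that these cannot exist. The
same relation determines which multiplicative self-maps of $p$-complete
complex bordism are strictly commutative.
\end{abstract}

The most useful genera of manifolds come from maps of ring spectra, and
these maps tend to respect all of the available multiplicative structure.
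At chromatic height $1$, the $\widehat A$-genus comes from an $E_\infty$
map $MO\cov 4=MSpin\to KO$ \cite{joachim}. At height $2$, the Witten genus
comes from an $E_\infty$ map $MO\cov 8=MString\to tmf$ \cite{ahr}. The
characteristic series of the first is built from Bernoulli numbers, and
that of the second from Eisenstein series.

Behrens and Lawson continued the sequence of targets to all heights
\cite{taf}. To a prime $p$ and a suitable unitary Shimura variety of
signature $(1,n-1)$ they attach an $E_\infty$ ring spectrum $\TAF$ of
height $n$, whose homotopy is approximated by automorphic forms. This
raises the question of whether the sequence of orientations continues as
well: is there an $E_\infty$ map $MO\cov N\to\TAF$ for some $N$?

The negative results known to us come from torsion. Hovey showed that
for $p>3$ there is no map of ring spectra from $MO\cov N$ to the higher
real $K$-theory $EO_{p-1}$ \cite{hovey}. By work of Behrens--Hopkins
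\cite{behrens-hopkins}, this excludes orientations of certain spectra
$\TAF$ of height $p-1$ for $p=5$ and $p=7$. That argument needs a point
of the Shimura stack with an automorphism of order $p$, and it says
nothing once the level is small. Nor is there an obstruction at an
individual geometric point of height $n$: Lubin--Tate spectra with
algebraically closed residue field admit $E_\infty$ maps from $MU$, by
Burklund--Schlank--Yuan \cite[8.13]{bsy}.

In this paper we answer the question, and locate the obstruction in a
version of the filtration of Hopkins and
Lawson \cite{hopkins-lawson}. They take Thom spectra along the
Arone--Lesh filtration of connective $K$-theory \cite{arone-lesh}, and
so break an $E_\infty$ complex orientation into a sequence of partial
orientations. The first is a Thom class, and at a prime $p$ the next
constraint is a condition on power operations which appears at stage $p$.

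Their filtration can be suspended. For integers $r,d\geq 1$, let $M(r,d)$
be the Thom spectrum of $d$ times the universal bundle over
$BU\cov{2r+2}$, so that $M(r,1)=MU\cov{2r+2}$. We obtain a sequence of
$E_\infty$ Thom spectra
\[
\mb S\to M_1(r,d)\to M_2(r,d)\to\cdots\to M(r,d),
\]
and we can ask how far along it an orientation of $\TAF$ extends.

\begin{thm}\label{thm:main}
Let $\TAF$ be a Behrens--Lawson spectrum of height $n$, at any prime $p$
and any level. Suppose that $n\geq 3$, or that $n=2$ and the Shimura
curve is compact.
\begin{enumerate}
\item There is no $H_\infty$ map $M_p(r,d)\to\TAF$ for any $r,d\geq 1$.
\item There is no $H_\infty$ map, and so no $E_\infty$ map, to $\TAF$
  from $MO\cov N$ or $MU\cov N$ for any $N$, from $MSpin^c$, or from
  $MSp$. For every $N\geq 2$, the $J$-homomorphism
  $ku\cov N\to bgl_1(\TAF)$ has infinite order.
\item If the Shimura variety is compact and the level is neat, then for
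  all sufficiently large $r$ there are $E_\infty$ maps
  $M_m(r,d)\to\TAF$ for all $m<p$ and all $d$.
\end{enumerate}
\end{thm}

The mechanism is easiest to see for lattices $\Lambda\subset\mb C$. The
derivatives of the Weierstrass function are sums over $\Lambda$, so
enlarging the lattice replaces them by sums of translates. Every nonzero
element of $(\mb Z/p)^2$ lies in exactly one subgroup of order $p$, and
therefore their Laurent coefficients, the Eisenstein series, satisfy
\[
\sum_{[\Lambda':\Lambda]=p}G_k(\Lambda')=p\,G_k(\Lambda)+G_k(p^{-1}\Lambda).
\]
We show that stage $p$ of the filtration produces a function of the same
kind on a formal group of any height. Its coefficients satisfy this
identity separately for \emph{each} subgroup $(\mb Z/p)^2$ of the
$p$-torsion. For $k\geq 4$, such an identity is incompatible with a
nonzero maximum of the Petersson norm. The classical Eisenstein series
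escape by being unbounded at the cusps. When $n\geq 3$, there are enough
subgroups to apply the maximum principle on finite sets of CM points, and
the cusps are of no help.

At height $2$ the displayed identity is the Hecke eigenvalue condition
which Ando--Hopkins--Rezk obtained from the $K(2)$-local logarithm
\cite{ahr}, and our classes $G_k$ are theirs. The use of norms along
isogenies to study orientations is due to Ando \cite{ando}, and to
Ando--Hopkins--Strickland for $MSU$ and $MU\cov 6$ \cite{ahs}. Senger
used the Hopkins--Lawson tower to construct orientations at height $2$
\cite{senger}. Our maximum principle is modelled on the classical bound
for the Hecke eigenvalues of a cusp form.

The identity also applies when the target is $MU$ itself. Every
multiplicative self-map of $MU$ lifts to an $E_2$ map
\cite{chadwick-mandell}, whereas Johnson--Noel showed for $p\leq 13$ that
Quillen's idempotent is not $H_\infty$ \cite{johnson-noel}; see also
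\cite{atypical}. In the last section we obtain a classification.

\begin{thm}\label{thm:mu}
Let $x$ be the canonical complex orientation of $MU^\wedge_p$, and let
$x'$ be any other. The following are equivalent.
\begin{enumerate}
\item The orientation $x'$ extends to stage $p$ of the Hopkins--Lawson
  filtration.
\item The orientation $x'$ comes from an $E_\infty$ map $MU\to MU^\wedge_p$.
\item There is a $\mb Z_p$-valued measure $\mu$ on $\mb Z_p^\times$, of
  total mass $1$, such that
  \[
  x'=x\cdot\exp\int\log\Big(\frac{[\lambda](x)}{\lambda x}\Big)\,d\mu(\lambda).
  \]
\end{enumerate}
\end{thm}

\begin{rmk}
Theorem~\ref{thm:main} concerns structured maps, and we do not decide
which spectra $\TAF$ admit orientations in the homotopy category.
Theorem~\ref{thm:mu} says which orientations have an $E_\infty$ lift, and
we do not determine how many lifts there are.
\end{rmk}

\section{The filtration of connective covers}

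We fix a prime $p$ throughout. Write $bu\simeq\Sigma^2ku$ for the
connected cover of $ku$, $\beta$ for the Bott class, and
$J\co bu\to bgl_1(\mb S)$ for the $J$-homomorphism. A map of connective
spectra $y\to bu$ has an $E_\infty$ Thom spectrum, and $E_\infty$ maps
from it to $R$ correspond to nullhomotopies of the composite
$y\to bgl_1(R)$ \cite{abghr}.

Arone and Lesh begin with the $E_\infty$ space $B_0=\coprod BU(j)$ and
form $B_m$ from $B_{m-1}$ by collapsing the component of rank $m$ in the
category of $E_\infty$ spaces. We need the following properties of this
construction \cite{arone-lesh}, which are summarized in
\cite[\S\S1--2]{hopkins-lawson}.

\begin{prop}\label{prop:al}
There are maps $B_0\to B_1\to B_2\to\cdots$ of $E_\infty$ spaces over
$\mb N$, with associated spectra $ku=b_0\to b_1\to\cdots$, having the
following properties. Let $x_m$ be the homotopy fiber of $ku\to b_m$.
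\begin{enumerate}
\item For $j\leq m$, the part of $B_m$ over $j\in\mb N$ is contractible.
\item We have $x_1\simeq\Sigma^\infty\CP^\infty$ and $\hocolim x_m\simeq bu$.
\item The map $x_{m-1}\to x_m$ is a $p$-local equivalence unless $m$ is
  a power of $p$.
\end{enumerate}
\end{prop}

\begin{defn}
For $r,d\geq 1$, let $M_m(r,d)$ be the Thom spectrum of the composite
\[
\Sigma^{2r}x_m\to\Sigma^{2r}bu\xrightarrow{d\beta^r}bu.
\]
\end{defn}

The homotopy colimit over $m$ is $M(r,d)$. The same formula with $r=0$
and $d=1$ gives the spectra $MX_m$ of \cite{hopkins-lawson}.

For an $E_\infty$ space $X$ and a map $a\co Z\to X$, let $\tr(a)$ be the
composite
\[
BC_p\times Z\to(Z^p)_{h\Sigma_p}\to(X^p)_{h\Sigma_p}\to X.
\]
This is natural in $E_\infty$ maps. If $X$ is an infinite loop space, it
is the transfer for the cover $EC_p\times Z\to BC_p\times Z$, and so it
commutes with suspension. If $X=B_0$, it sends a vector bundle $V$ to
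$\bigoplus_\chi V\otimes\chi$, where $\chi$ runs over the characters of
$C_p$. If $X$ is the multiplicative space of an $E_\infty$ ring spectrum
$E$, it is the total power operation $P\co E^0(Z)\to E^0(BC_p\times Z)$.

The following relation is imposed at stage $p$.

\begin{prop}\label{prop:relation}
There are classes $[L]\in x_p^0(Z)$, natural in complex line bundles
$L\to Z$, which lift $L-1\in bu^0(Z)$, vanish when $L$ is trivial, and
satisfy
\[
\tr[L]=\sum_\chi\big([L\otimes\chi]-[\chi]\big)
\quad\text{in }x_p^0(BC_p\times Z).
\]
\end{prop}

\begin{proof}
Let $Y$ be the homotopy pullback $B_0\times_{B_p}B_0$ of $E_\infty$
spaces. The cofiber of the diagonal $ku\to ku\times_{b_p}ku$ is $x_p$,
and so we have a map of $E_\infty$ spaces
\[
Y\to\Omega^\infty(ku\times_{b_p}ku)\to\Omega^\infty x_p
\]
which is null on the diagonal and lifts the difference of the two
projections to $\Omega^\infty ku$.

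By Proposition~\ref{prop:al}, the $E_\infty$ map $Y\to B_0\times B_0$
identifies the part of $Y$ of rank $j\leq p$ with $BU(j)\times BU(j)$.
A pair of vector bundles of equal rank $j\leq p$ therefore determines a
class $[V,W]\in x_p^0(Z)$ lifting $V-W$, with $[V,V]=0$. These classes
respect sums and transfers whenever the resulting rank is at most $p$.

Set $[L]=[L,1]$. Then
\[
\tr[L]=\Big[\bigoplus_\chi L\otimes\chi,\ \bigoplus_\chi\chi\Big]
=\sum_\chi[L\otimes\chi,\chi].
\]
Finally, $[L\otimes\chi,\chi]+[\chi,1]$ and $[L\otimes\chi,1]+[\chi,\chi]$
are the classes of isomorphic pairs of rank $2\leq p$. Hence
$[L\otimes\chi,\chi]=[L\otimes\chi]-[\chi]$.
\end{proof}

\section{Characteristic series}

In this section and the next we fix $r$ and $d$. Write $M=M_p(r,d)$ and
$X=\Omega^\infty\Sigma^{2r}x_p$. A map of ring spectra $t\co M\to R$ is a
Thom class, and so two such maps have a ratio $t/t'\in R^0(X)^\times$.

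\begin{lem}\label{lem:ratio}
If $R$ is an $E_\infty$ ring spectrum and $t,t'\co M\to R$ are $H_\infty$
maps, their ratio $h$ satisfies
\[
h(a+b)=h(a)h(b)\qquad\text{and}\qquad h(\tr\,a)=P(h(a))
\]
for all $a,b\co Z\to X$.
\end{lem}

\begin{proof}
The product on $M$ and the structure map $(M^{\wedge p})_{h\Sigma_p}\to M$
are the maps of Thom spectra induced by the sum on $X$ and by the
structure map $\theta\co(X^p)_{h\Sigma_p}\to X$ \cite[IX.7]{lms}. The
first formula follows because $t$ and $t'$ are multiplicative. For the
second, write $\mathcal P$ for the external $p$-th power operation. The
$H_\infty$ condition gives $\theta^*t=\mathcal P(t)$ and
$\theta^*t'=\mathcal P(t')$. Since
$\mathcal P(ht')=\mathcal P(h)\mathcal P(t')$, we have
$\theta^*h=\mathcal P(h)$, and we pull this back to $BC_p\times Z$.
\end{proof}

Let $L$ be the universal line bundle, $z\in H^2(\CP^\infty;\mb Q)$ its
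first Chern class, and $\sigma$ the generator of the stable cohomotopy
group $\widetilde\pi^{2r}(S^{2r})$. We have a class
\[
\alpha=\sigma\cdot[L]\co S^{2r}\times\CP^\infty\to X,
\]
which factors through the smash product. The associated virtual bundle
has Chern character $d\sigma(e^z-1)$. Let $t_{\mb Q}$ denote the
composite $M\to MU\to H\mb Q\to R_{\mb Q}$.

\begin{defn}
For a map of ring spectra $t\co M\to R$, the classes
$G_k\in\pi_{2k}R\otimes\mb Q$ for $k>r$ are defined by
\[
(t/t_{\mb Q})(\alpha)=1+\sigma\sum_{j\geq 1}G_{r+j}\frac{z^j}{j!}.
\]
\end{defn}

These are natural in $R$. Now suppose that $R$ has a complex orientation
$x$, giving a second map $t_x\co M\to MU\to R$. Rationally $z$ is the
logarithm of $x$, and the invariant derivation $\partial=d/dz$ is defined
on $R^*\pow x$. Define $g\in\widetilde R^{-2r}(\CP^\infty)$ by
$(t/t_x)(\alpha)=1+\sigma g$, and set
\[
\wp=\partial g+d\cdot\partial^{r+1}\log x\ \in\ x^{-r-1}R^*\pow x.
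\]

\begin{prop}\label{prop:laurent}
The Laurent expansion of $\wp$ in $z$ is
\[
\wp=\frac{(-1)^r\,r!\,d}{z^{r+1}}+\sum_{k>r}G_k\frac{z^{k-r-1}}{(k-r-1)!}.
\]
\end{prop}

\begin{proof}
Write $\log(x/z)=\sum a_kz^k/k!$. By the splitting principle, the value
of $t_x/t_{\mb Q}$ on a virtual bundle $\xi$ is
$\exp\sum a_k\,\mathrm{ch}_k(\xi)$. As $\sigma^2=0$, its value on $\alpha$
is $1+d\sigma\sum_{j\geq1}a_{r+j}z^j/j!$. Therefore
$g=\sum_{j\geq 1}(G_{r+j}-da_{r+j})z^j/j!$. On the other hand,
\[
\partial^{r+1}\log x=\frac{(-1)^rr!}{z^{r+1}}
+\sum_{j\geq1}a_{r+j}\frac{z^{j-1}}{(j-1)!},
\]
and the terms involving $a_{r+j}$ cancel in $\wp$.
\end{proof}

\section{Power operations}\label{sec:power}

Let $E$ be the Lubin--Tate spectrum of a formal group $\Gamma$ of height
$n$ over a finite field $\kappa$. Write $\mb G$ for the universal
deformation and $\omega=\pi_2E$ for its module of invariant
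differentials. Elements of $E^{-2k}(\CP^\infty)$ are functions on $\mb G$
with values in $\omega^k$. In these terms $\partial$ is the exterior
derivative, and so it commutes with translations and with pullback along
homomorphisms.

Let $\OO$ be the ring of integers in a finite extension of $\mb Q_p$. A
continuous homomorphism $y\co E^0\to\OO$ classifies a formal group
$\mb G_y$ over $\OO$, an embedding of $\kappa$ in the residue field, and
an identification of the reduction of $\mb G_y$ with the base change of
$\Gamma$. We enlarge $\OO$ whenever necessary so that the $p$-torsion
points of $\mb G_y$ are rational. If $H\subset\mb G_y(\OO)$ is a subgroup
of order $p^j$, the quotient isogeny reduces to the $j$-fold Frobenius.
This makes the quotient into a deformation, for the Frobenius twist of
the embedding of $\kappa$. We write $y_H$ for its classifying map and
\[
\phi_H\co\mb G_y\to\mb G_{y_H}
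\]
for the isogeny. If $H\subset C$ then $y_C=(y_H)_{C/H}$.

We use two known results.
\begin{itemize}
\item The operation $P$ is a ring homomorphism modulo the transfer ideal
  $I_{tr}$. A generator of a subgroup $H\subset\mb G_y(\OO)$ of order $p$
  extends $y$ to $E^0(BC_p)/I_{tr}$, and the characters of $C_p$ then
  correspond to the points of $H$. Under this specialization, $P$ becomes
  $y_H$ on $E^0$ and $f\mapsto\phi_H^*(f_{y_H})$ on $E^0(\CP^\infty)$
  \cite[3.25, 12.12]{ahs}.
\item There is an $H_\infty$ map $MU\to E$. Its orientation $x$ is norm
  coherent: $\phi_H^*(x_{y_H})$ is a constant multiple of
  $\prod_{c\in H}x_y({-}+c)$ \cite{ando,zhu}; see also
  \cite[\S1]{rezk}.
\end{itemize}
By naturality for $S^2\subset\CP^\infty$ and for $(S^2)^r\to S^{2r}$, the
first result also shows that $P$ specializes to
$f\mapsto\phi_H^*(f_{y_H})$ on $\widetilde E^0(S^{2r}\wedge\CP^\infty)$,
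where $\phi_H^*$ now acts on the coefficients $\omega^r$ as well.

For the rest of the section we fix an $H_\infty$ map $t\co M\to E$, and
form $g$ and $\wp$ using an $H_\infty$ orientation $x$.

\begin{prop}\label{prop:distribution}
For any $y$ and any subgroup $H\subset\mb G_y(\OO)$ of order $p$, we have
\[
\phi_H^*(\wp_{y_H})=\sum_{c\in H}\wp_y({-}+c).
\]
\end{prop}

\begin{proof}
Let $h=t/t_x$. By Proposition~\ref{prop:relation} and
Lemma~\ref{lem:ratio},
\[
P(1+\sigma g)=h(\tr\,\alpha)
=\prod_\chi\frac{h(\sigma[L\otimes\chi])}{h(\sigma[\chi])}
=1+\sigma\sum_\chi\big(g(L\otimes\chi)-g(\chi)\big).
\]
Specializing gives
$\phi_H^*(g_{y_H})=\sum_{c\in H}(g_y({-}+c)-g_y(c))$. After applying
$\partial$, we find that $\partial g$ satisfies the desired relation.
So does $\partial^{r+1}\log x$, by norm coherence.
\end{proof}

\begin{cor}\label{cor:ranktwo}
Let $C\subset\mb G_y(\OO)$ be isomorphic to $(\mb Z/p)^2$. For each
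$k>r$, the element $f=G_k$ satisfies
\begin{equation}\label{eq:ranktwo}
\sum_{H\subset C,\ |H|=p}\phi_H^*f(y_H)=p\,f(y)+\phi_C^*f(y_C)
\end{equation}
in $\omega_y^k\otimes\mb Q$.
\end{cor}

\begin{proof}
Two applications of Proposition~\ref{prop:distribution} show that
$\phi_C^*(\wp_{y_C})$ is the sum of the translates of $\wp_y$ by $C$. The
origin lies in all $p+1$ of the subgroups $H$, and every other point of
$C$ lies in exactly one. Hence
\[
\sum_H\phi_H^*(\wp_{y_H})=p\,\wp_y+\phi_C^*(\wp_{y_C}).
\]
Isogenies commute with logarithms, so we may compare Laurent coefficients
using Proposition~\ref{prop:laurent}.
\end{proof}

\begin{prop}\label{prop:nonzero}
For any $y$, infinitely many of the values $G_k(y)$ are nonzero.
\end{prop}

\begin{proof}
Trivialize $\omega_y$. If the claim fails, then by
Proposition~\ref{prop:laurent} there is a polynomial $Q$ with
$Q(0)\neq0$ such that
\[
(z/x)^{r+1}\cdot x^{r+1}\wp_y=Q(z).
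\]
The series $x^{r+1}\wp_y$ has coefficients in $\OO$, and $z/x$ converges
on the open unit disc. We may therefore evaluate at a nonzero $p$-torsion
point. The logarithm $z$ vanishes there, and we obtain $0=Q(0)$.
\end{proof}

\section{Shimura varieties}

We now recall the setting of \cite{taf}. Let $F$ be an imaginary
quadratic field in which $p$ splits as $u\bar u$. Let $B$ be a central
simple $F$-algebra of dimension $n^2$, split at $u$ and $\bar u$, with a
positive involution of the second kind and a maximal order $\OO_B$ whose
$p$-localization is stable under it. One also fixes a free $B$-module of
rank one with a compatible alternating form of signature $(1,n-1)$, and
a compact open subgroup $K^p$ of the prime-to-$p$ finite adelic points of
its similitude group.

The stack $\Sh$ over $\mb Z_p$ classifies tuples $(A,i,\lambda,\eta)$ up
to prime-to-$p$ isogeny. Here $A$ is an abelian scheme of dimension
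$n^2$, $i$ is an action of $\OO_{B,(p)}$, $\lambda$ is a compatible
prime-to-$p$ polarization up to scalars, and $\eta$ is a $K^p$-level
structure. By Morita equivalence, the $u$-part of $A[p^\infty]$ is a sum
of $n$ copies of a $p$-divisible group $\mb G$ of height $n$, which is
required to have dimension one. We write $\omega$ for its line bundle of
invariant differentials.

From now on $n\geq 2$ and $K^p$ is neat, so that $\Sh$ is a smooth
quasi-projective scheme of relative dimension $n-1$ \cite{kottwitz}. We
will use the following facts.
\begin{itemize}
\item The spectrum $\TAF$ is the global sections of a sheaf of $E_\infty$
  ring spectra on the $p$-completion $\Sh^\wedge_p$, with homotopy
  sheaves $\omega^k$ in degree $2k$ and zero in odd degrees
  \cite[Ch.~8]{taf}.
\item There are closed points $s$ in the special fiber at which $\mb G$
  is a formal group of height $n$. At such a point,
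  $\widehat\OO_{\Sh,s}$ is the Lubin--Tate ring of $\mb G_s$. There is an
  $E_\infty$ map $\TAF\to E_s$ to the Lubin--Tate spectrum, given on
  homotopy by restricting sections of $\omega^k$ to the formal
  neighborhood of $s$ \cite[Ch.~7, 14]{taf}.
\item There is a smooth proper toroidal compactification $\Sh^{tor}$,
  over which $\omega$ has a canonical extension \cite{lan-book}. Unless
  $\Sh$ is a noncompact curve, Koecher's principle holds with
  coefficients in any $\mb Z_p$-algebra: sections of $\omega^k$ extend
  uniquely from $\Sh$ to $\Sh^{tor}$ \cite[2.3]{lan-koecher}.
\end{itemize}

\begin{lem}\label{lem:algebraic}
Unless $\Sh$ is a noncompact curve, every section of $\omega^k$ over
$\Sh^\wedge_p$ comes from a section over $\Sh$.
\end{lem}

\begin{proof}
Koecher's principle modulo each power of $p$ extends the section to the
$p$-completion of $\Sh^{tor}$. As $\Sh^{tor}$ is proper, the theorem on
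formal functions applies.
\end{proof}

Next we describe isogenies. Let $y=(A,i,\lambda,\eta)$ be a point of
$\Sh$ over $\OO$ or over a field of characteristic zero, and let
$H\subset\mb G_y$ be a finite flat subgroup of order $p$. Let
$N\subset A[p]$ be the sum of $H^n\subset A[u]$ and its annihilator in
$A[\bar u]$ under the Weil pairing. The quotient $\phi\co A\to A/N$
carries an action of $\OO_{B,(p)}$, a prime-to-$p$ polarization
$\lambda'$ with $\phi^*\lambda'=p\lambda$, and the level structure
$\phi\circ\eta$. We obtain a new point of $\Sh$, whose $p$-divisible
group is $\mb G_y/H$.

\begin{lem}\label{lem:compatible}
Suppose $y\in\Sh(\OO)$ is centered at a closed point $s$ of height $n$,
so that it is given by a map $E_s^0\to\OO$. Then the point just
constructed is the point $y_H$ of Section~\ref{sec:power}, and $\phi$
induces $\phi_H$.
\end{lem}

\begin{proof}
Over the residue field, $H$ is the kernel of Frobenius on $\mb G_y$. The
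kernel of Frobenius on $A$ is its own annihilator in $A[p]$, and so it is
the reduction of $N$. Thus $\phi$ reduces to the relative Frobenius
$A\to A^{(p)}$. This isogeny pulls $\lambda^{(p)}$ back to $p\lambda$ and
carries $\eta$ to $\eta^{(p)}$. The new point is therefore a lift of the
Frobenius twist of the reduction of $y$, and so it is again centered at
$s$. Such a lift is determined by the corresponding deformation of
formal groups, which is $\mb G_y/H$, identified through Frobenius. This
is the definition of $y_H$.
\end{proof}

We use the notation $y_H$ and $\phi_H$ at all points from here on, and
define $y_C$ and $\phi_C$ by iteration. Equation~(\ref{eq:ranktwo}) then
makes sense for any section $f$ of $\omega^k$ on the generic fiber.

Fix an isomorphism $\Qbar\cong\mb C$. We recall the complex uniformization
\cite[\S8]{kottwitz}. Given $y_0\in\Sh(\mb C)$, let $V$ be the rational
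first homology of its abelian variety, with its $B$-action and Riemann
form. Let $D$ be the space of $B$-linear complex structures on
$V\otimes\mb R$ which this form polarizes; it is a ball of dimension
$n-1$. Let $V_u\cong\mb Q_p^n$ be the rational Tate module of
$\mb G_{y_0}$. A lattice $\Lambda\subset V_u$ and an integer $m$ determine
a unique lattice in $V\otimes\mb Q_p$ which has $u$-part $\Lambda^n$ and
is self-dual for $p^m$ times the form. Together with $\tau\in D$ and the
level structure of $y_0$, they define a point $y(\tau,\Lambda,m)$. These
points have the following properties.
\begin{itemize}
\item For fixed $\Lambda$ and $m$, they fill out a connected component of
  $\Sh(\mb C)$, which is an arithmetic quotient of $D$. The point $y_0$
  has the form $y(\tau_0,\Lambda_0,0)$.
\item The $p$-torsion of $\mb G$ at $y(\tau,\Lambda,m)$ is
  $p^{-1}\Lambda/\Lambda$. If $H=\Lambda'/\Lambda$ has order $p$, then
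  $y(\tau,\Lambda,m)_H=y(\tau,\Lambda',m+1)$.
\item If a $B$-linear similitude of $V$ has positive multiplier and
  preserves the level structure, then triples related by it define the
  same point.
\end{itemize}
In particular, $y_C$ does not depend on the intermediate subgroup used to
define it.

\begin{lem}\label{lem:compact}
If $B$ is not isomorphic to $M_n(F)$, then $\Sh(\mb C)$ is compact.
\end{lem}

\begin{proof}
In this case $B$ is a matrix algebra over a division algebra of degree
$\delta\geq2$. After tensoring with $\mb R$ and applying Morita
equivalence, a nonzero totally isotropic $B$-submodule of $V$ would give
a totally isotropic subspace of dimension at least $\delta$ in a
hermitian space of signature $(1,n-1)$. This is impossible. The form is
thus anisotropic, and the arithmetic quotients of $D$ are compact
\cite[\S5]{borel}.
\end{proof}

\section{A vanishing theorem}

In this section we assume that $n\geq3$ or that $\Sh(\mb C)$ is compact.
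Let $T\subset\Sh(\Qbar)$ be the set of points which have good reduction
at a closed point of height $n$. It is nonempty and open in the $p$-adic
topology. Let $\Sh'$ be the union of the components of $\Sh_{\Qbar}$
which meet $T$. These components are smooth and connected, so $T$ is
Zariski dense in $\Sh'$.

\begin{lem}\label{lem:stable}
If $y_0$ lies in $\Sh'$, so do all of the points $y(\tau,\Lambda,m)$.
\end{lem}

\begin{proof}
Choose $\tau_1$ such that $y(\tau_1,\Lambda_0,0)$ is in $T$. The abelian
variety of $y(\tau_1,\Lambda,m)$ is $B$-linearly isogenous to that of
$y(\tau_1,\Lambda_0,0)$. It therefore has good reduction, and its
endomorphisms, polarization, and level structure extend over the ring of
integers. Its group $\mb G$ is isogenous to a formal group of height $n$,
and so is one itself. Thus $y(\tau_1,\Lambda,m)$ is in $T$, and it lies
on the same component as $y(\tau,\Lambda,m)$.
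\end{proof}

\begin{lem}\label{lem:metric}
There is a continuous hermitian metric on $\omega$ over $\Sh(\mb C)$ such
that $|\phi_H^*v|=p^{1/2}|v|$ whenever $H$ has order $p$.
\end{lem}

\begin{proof}
Write $\widehat{\mb Z}^{(p)}=\prod_{\ell\neq p}\mb Z_\ell$. Every
prime-to-$p$ finite idele is uniquely the product of a positive element
of $\mb Z_{(p)}^\times$ and a unit of $\widehat{\mb Z}^{(p)}$. There is
therefore a unique polarization in the class of $\lambda$ for which the
multiplier of the similitude $\eta$ is a unit of $\widehat{\mb Z}^{(p)}$.
This condition depends only on the $K^p$-orbit of $\eta$, because $K^p$
is compact. The Riemann form of this polarization gives a hermitian
metric on $\mathrm{Lie}(A)$, and hence on the summand $\omega$ of its
dual. It varies continuously with the point.

Since $p$ is a unit of $\widehat{\mb Z}^{(p)}$, the polarization
$\lambda'$ with $\phi^*\lambda'=p\lambda$ is normalized whenever
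$\lambda$ is. Thus $\phi$ multiplies lengths by $p^{1/2}$ on Lie
algebras, and so does its transpose.
\end{proof}

\begin{defn}
A subset $S\subset\Sh'(\mb C)$ is \emph{saturated} if each of its points
has the form $y_C$, for some $y\in S$ and some subgroup
$C\cong(\mb Z/p)^2$ of $\mb G_y$ such that $y_H\in S$ for all
$H\subset C$ of order $p$.
\end{defn}

\begin{prop}\label{prop:saturated}
The union of the compact saturated subsets is dense in $\Sh'(\mb C)$.
\end{prop}

\begin{proof}
The set $\Sh'(\mb C)$ is itself saturated. Indeed, given
$y_0=y(\tau_0,\Lambda_0,0)$, choose $\Lambda\subset\Lambda_0$ with
quotient $(\mb Z/p)^2$, take $y=y(\tau_0,\Lambda,-2)$, and apply
Lemma~\ref{lem:stable}. This settles the compact case.

By Lemma~\ref{lem:compact}, we may now assume that $B=M_n(F)$ and
$n\geq3$. Fix $y_0\in\Sh'(\mb C)$. Morita equivalence replaces $V$ by a
hermitian space $W$ over $F$ of signature $(1,n-1)$, and identifies $D$
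with the space of positive lines in $W\otimes\mb R$. We have
$W\otimes\mb Q_p=W_u\oplus W_{\bar u}$, where the summands are dual to
each other and $W_u\cong V_u$.

Consider vectors $w\in W$ which are positive and whose components satisfy
\[
w_u\in\Lambda_0,\qquad w_{\bar u}\in\Lambda_0^\vee,\qquad
\langle w_u,w_{\bar u}\rangle\in\mb Z_p^\times.
\]
The conditions at $p$ define a nonempty open subset of $W\otimes\mb Q_p$.
By weak approximation, the lines $\tau$ spanned by such vectors are dense
in $D$. It suffices to put each of the corresponding points
$y(\tau,\Lambda_0,0)$ in a finite saturated set.

Let $W_1=Fw$ and $W_2=W_1^\perp$. By the conditions at $p$, the lattice
$\Lambda_0$ is the sum of its intersections with $W_{1,u}$ and $W_{2,u}$.
Thus $y(\tau,\Lambda_0,0)$ belongs to the set
\[
S=\{\,y(\tau,\Lambda_1\oplus\Lambda_2,m)\ :\
\Lambda_i\subset W_{i,u}\text{ a lattice},\ m\in\mb Z\,\},
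\]
which is contained in $\Sh'$ by Lemma~\ref{lem:stable}. Since $W_{2,u}$
has dimension $n-1\geq2$, every $\Lambda_2$ has a sublattice with
quotient $(\mb Z/p)^2$. Therefore $S$ is saturated.

It remains to see that $S$ is finite. Let $I$ be the algebraic group of
similitudes of $W$ which preserve $W_1$ and $W_2$. Then
\[
I(\mb Q_p)\cong GL(W_{1,u})\times GL(W_{2,u})\times\mb Q_p^\times
\]
acts transitively on the triples $(\Lambda_1,\Lambda_2,m)$, with compact
open stabilizers. Elements of $I(\mb Q)$ fix $\tau$ and have positive
multiplier. Those which preserve the level structure are the ones lying
in a certain compact open subgroup of the prime-to-$p$ finite adelic
points. By finiteness of the class number of $I$ \cite[5.1]{borel}, they
have finitely many orbits on the set of triples. Triples in the same
orbit define the same point of $S$.
\end{proof}

\begin{thm}\label{thm:vanishing}
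Let $k\geq4$, and let $f$ be a section of $\omega^k$ over $\Sh_{\Qbar}$.
If $f$ satisfies equation~(\ref{eq:ranktwo}) for all $y\in T$ and all
subgroups $C\cong(\mb Z/p)^2$ of $\mb G_y$, then $f$ vanishes on $\Sh'$.
\end{thm}

\begin{proof}
Pairs $(y,C)$ form a finite \'etale cover of $\Sh'$, and the difference
of the two sides of equation~(\ref{eq:ranktwo}) is an algebraic section
of $\omega^k$ on this cover. It vanishes on the preimage of $T$, which is
Zariski dense. The equation therefore holds for all $y\in\Sh'(\mb C)$.

Let $S$ be a nonempty compact saturated set, and let $c$ be the maximum
of $|f|$ on $S$. Write a point where it is attained in the form $y_C$, as
in the definition of saturation. With $q=p^{k/2}$,
equation~(\ref{eq:ranktwo}) and Lemma~\ref{lem:metric} give
\[
q^2c=|\phi_C^*f(y_C)|\leq(p+1)qc+pc.
\]
However, $q\geq p^2\geq p+2$, and so $q^2\geq(p+1)q+q>(p+1)q+p$. Hence
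$c=0$. By Proposition~\ref{prop:saturated}, $f$ vanishes on a dense
subset of $\Sh'(\mb C)$.
\end{proof}

\section{Orientations of $\TAF$}

We can now assemble the results of the previous sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take the three statements in order.
\begin{enumerate}
\item Suppose that $t\co M_p(r,d)\to\TAF$ is an $H_\infty$ map. Passing
  to a smaller level subgroup gives an $E_\infty$ map out of $\TAF$, and
  so we may assume that the level is neat. The classes
  $G_k\in\pi_{2k}\TAF\otimes\mb Q$ determine sections of $\omega^k$ over
  $\Sh^\wedge_p$ with $p$ inverted. By Lemma~\ref{lem:algebraic}, these
  come from sections over $\Sh_{\mb Q_p}$.

  For each closed point $s$ of height $n$, the composite of $t$ with
  $\TAF\to E_s$ is an $H_\infty$ map whose characteristic classes are the
  restrictions of the $G_k$. By Corollary~\ref{cor:ranktwo} and
  Lemma~\ref{lem:compatible}, each $G_k$ satisfies
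  equation~(\ref{eq:ranktwo}) at every point of $T$.
  Theorem~\ref{thm:vanishing} then shows that $G_k$ vanishes on $T$
  whenever $k\geq4$. As $T$ is nonempty, this contradicts
  Proposition~\ref{prop:nonzero}.

\item If $2r+2\geq N$, there are $E_\infty$ maps
  \[
  M_p(r,1)\to MU\cov{2r+2}\to MU\cov N\to MO\cov N,
  \]
  and there is an $E_\infty$ map $MU\to MSpin^c$. The underlying real
  vector space of $U\otimes_{\mb C}\mb H$ is $U\oplus U$, compatibly with
  direct sums, which gives an $E_\infty$ map $M_p(r,2)\to MSp$. Finally,
  a nullhomotopy of $dJ$ on $ku\cov N$ gives an $E_\infty$ map
  $M(r,d)\to\TAF$. In each case, item 1 applies.

\item In this case $\Sh$ is proper. We first check that $\omega$ is
  ample, which can be done on the special fiber. Let $\mathcal L$ be the
  determinant of the Dieudonn\'e bundle of $\mb G$ there. Comparing the
  Hodge and conjugate filtrations gives $\mathcal L\cong\mathcal L^p$, so
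  $\mathcal L$ is torsion. The Hodge filtration also gives
  $\det\omega_{\mb G^\vee}\cong\omega\otimes\mathcal L^{-1}$. Thus the
  Hodge line bundle of $A$, which is ample \cite[7.2.4.1]{lan-book}, is
  $\omega^{2n}\otimes\mathcal L^{-n}$.

  By Serre vanishing, the descent spectral sequence
  \[
  H^s(\Sh^\wedge_p,\omega^k)\Rightarrow\pi_{2k-s}\TAF
  \]
  is concentrated on the line $s=0$ for large $k$. The odd homotopy groups
  of $\TAF$ therefore vanish in large degrees. The spectrum
  $\Sigma^{2r}x_1$ has cells only in even dimensions greater than $2r$,
  and so for large $r$ every map $\Sigma^{2r}x_1\to bgl_1(\TAF)$ is null.
  For $m<p$ the map $x_1\to x_m$ is a $p$-local equivalence, and the
  homotopy groups of $bgl_1(\TAF)$ are $p$-local above degree $1$. The
  same conclusion thus holds for $\Sigma^{2r}x_m$.\qedhere
\end{enumerate}
\end{proof}

\section{Self-maps of $MU$}

In this section we prove Theorem~\ref{thm:mu}. For a power series $y$ in
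$z$ with $y=cz+\cdots$ and $c$ invertible, define $a_k(y)$ by
\[
\log(y/cz)=\sum_{k\geq1}a_k(y)\frac{z^k}{k!}.
\]
The ring $\pi_*MU\otimes\mb Q$ is polynomial on the classes $a_k=a_k(x)$.
An orientation $x'$ of $MU^\wedge_p$ is therefore determined by
polynomials
\[
a_k(x')=P_k(a_1,\ldots,a_k)
\]
over $\mb Q_p$, where $P_k$ is homogeneous of weight $k$ and $a_j$ has
weight $j$. Condition 3 of the theorem says that
$P_k=(\int\lambda^k\,d\mu)\,a_k$.

By specialization, we obtain an operation $x\mapsto x'$ on the
coordinates of any formal group $\mb G$ over a finite flat
$\mb Z_p$-algebra $\OO$. For a finite subgroup $H$, Lubin's norm
$N_Hx=\prod_{c\in H}x({-}+c)$ is a coordinate on $\mb G/H$. We regard it
as a function on $\mb G$. The logarithm of $\mb G/H$ pulls back to a
constant multiple of $z$, so by homogeneity we still have
$a_k((N_Hx)')=P_k(a(N_Hx))$.

\begin{lem}\label{lem:norm}
Suppose $x'$ extends to $MX_p$. If $H$ is generated by a root of
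$[p](x)/x$, then $(N_Hx)'$ is a constant multiple of $N_H(x')$.
\end{lem}

\begin{proof}
A complex orientation $v$ determines a power operation $\Psi_v$ on
even-degree classes, which is a ring homomorphism modulo transfers
\cite[\S7]{hopkins-lawson}. For an orientation with torsion-free
$p$-local coefficients, extension to $MX_p$ is equivalent to Ando's
criterion $\Psi_v(v)=N_Hv$ in the universal case
\cite[Theorem 32]{hopkins-lawson}. This holds for both $x$ and $x'$.

It follows that $\Psi_x$, applied to coefficients, classifies the formal
group law of $N_Hx$, and hence that $\Psi_x(x')=(N_Hx)'$. On classes of
degree $2$, the operations $\Psi_x$ and $\Psi_{x'}$ differ by the ratio
of the two Thom classes of the regular representation. This ratio is a
unit in the cohomology of $BC_p$, and so it specializes to a constant.
\end{proof}

\begin{prop}\label{prop:linear}
If $x'$ extends to $MX_p$, then $P_k=c_ka_k$ for some $c_k\in\mb Q_p$.
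\end{prop}

\begin{proof}
Take $\mb G$ of height $2$ over a ring of integers $\OO$, with
$C=\mb G[p](\OO)$ of order $p^2$. For any coordinate $x$ we have
\[
\prod_HN_Hx=x^p\cdot N_Cx,
\]
where $H$ runs over the subgroups of order $p$. Write
$a=(a_j(x))_{j\leq k}$. Then $a(N_Hx)=a+b_H$ and
$a(N_Cx)=a+\sum_Hb_H$, where the $j$-th entry of $b_H$ is
$\sum_{c\in H\setminus0}(\partial^j\log x)(c)$. The same product formula
holds for $x'$. Applying Lemma~\ref{lem:norm} once for each $H$ and twice
for $C$, we find that
\begin{equation}\label{eq:functional}
\sum_HP_k(a+b_H)=p\,P_k(a)+P_k\Big(a+\sum_Hb_H\Big).
\end{equation}

We may multiply $x$ by $1+f(x)$, where $f$ is a polynomial over $p\OO$
vanishing on $C$. By Hermite interpolation, this changes the first $k$
derivatives of $\log x$ at the points of $C$ by arbitrary sufficiently
small amounts. The sets $H\setminus0$ are disjoint, so the tuples
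$(a,(b_H))$ which occur contain a $p$-adic open set. Hence
equation~(\ref{eq:functional}) is an identity of polynomials. Setting $a$
and all but two of the $b_H$ equal to zero shows that $P_k$ is additive.
It is therefore linear, and it has weight $k$.
\end{proof}

The argument for the support of the measure below is the one used to
recognize infinite loop self-maps of $BU$ through transfers \cite{mst}.

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
It is clear that condition 2 implies condition 1. Assume condition 1, and
let $\Theta$ be the operator on power series in $z$ which kills constants
and multiplies $z^k$ by $c_k$. We specialize to the multiplicative group,
with $x=e^z-1$.

Over $\mb Z_p[\epsilon]/(\epsilon^2)$, Proposition~\ref{prop:linear}
gives $(x(1+\epsilon f))'=x'(1+\epsilon\Theta f)$ for
$f\in x\mb Z_p\pow x$. Thus $\Theta(x)$ lies in $x\mb Z_p\pow x$. By
Mahler's theorem, there is a measure $\nu$ on $\mb Z_p$ of mass $1$ with
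$1+\Theta(x)=\int e^{\lambda z}\,d\nu$; that is,
$c_k=\int\lambda^k\,d\nu$.

Next adjoin a primitive $p$-th root of unity, and let $H$ be the subgroup
that it generates. Write $\mathrm{Tr}(f)$ for the sum of the translates
of $f$ by $H$. Lemma~\ref{lem:norm}, applied to $x(1+\epsilon f)$, shows
that $\mathrm{Tr}(\Theta f)-\Theta\,\mathrm{Tr}(f)$ is constant. For
$f=x$ the trace is constant, and we conclude that
$\int_{p\mb Z_p}e^{\lambda z}\,d\nu$ is constant. Therefore
$\nu=\mu+m\delta_0$, where $\mu$ is a measure on $\mb Z_p^\times$ of mass
$1-m$. We now have
\[
\partial\log x'=\frac mz+\int\frac{\lambda e^{\lambda z}}{e^{\lambda z}-1}\,d\mu(\lambda).
\]
The left-hand side and the integral both lie in $x^{-1}\mb Z_p\pow x$, so
$mx$ is the product of $z$ with an element of $\mb Z_p\pow x$. Evaluating
at a nonzero torsion point gives $m=0$. This proves condition 3.

Finally, assume condition 3. Measures on $\mb Z_p^\times$ act on
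$KU^\wedge_p$, and hence on $bu^\wedge_p$, with $\mu$ acting on
$\pi_{2k}$ by $\int\lambda^k\,d\mu$. Choose primes $q_1,q_2\neq p$ which
topologically generate $\mb Z_p^\times$. Since $\mu$ has mass $1$, the
associated operation has the form
\[
\theta=1+(\psi^{q_1}-1)\theta_1+(\psi^{q_2}-1)\theta_2.
\]
The stable Adams conjecture, proved by Friedlander \cite{friedlander},
states that $J\psi^{q}\simeq J$ as maps of $p$-complete spectra out of
$bu^\wedge_p$ for any prime $q\neq p$. Hence $J\theta\simeq J$.

Precomposing the canonical nullhomotopy of
$bu^\wedge_p\to bgl_1(MU^\wedge_p)$ with $\theta$ therefore gives a new
nullhomotopy of $J$, and so an $E_\infty$ map $MU\to MU^\wedge_p$. The
class $a_k$ of an $E_\infty$ orientation is the value, on the generator of
$\pi_{2k}bu$, of the difference between its nullhomotopy and the unique
nullhomotopy coming from the rational sphere \cite{ahr}. Precomposition
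with $\theta$ multiplies this value by $\int\lambda^k\,d\mu$. The new map
thus has underlying orientation $x'$.
\end{proof}

\begin{cor}
Every $E_\infty$ self-equivalence of $MU$ is homotopic, as a map of
spectra, to the identity or to complex conjugation.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:mu} at $p=3$. The map acts by
$c_k=\int\lambda^k\,d\mu$ on the indecomposables of $\pi_{2k}MU$, which
form an infinite cyclic group, and so $c_k=\pm1$. Since
$\lambda^2\equiv1\pmod 3$ on $\mb Z_3^\times$ and $\mu$ has mass $1$, we
have $c_2\equiv1$ and $c_{k+2}\equiv c_k\pmod3$. Thus either $c_k=1$ for
all $k$, or $c_k=(-1)^k$ for all $k$. The corresponding orientations are
$x$ and $-[-1](x)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ando}
M.~Ando, \emph{Isogenies of formal group laws and power operations in the
cohomology theories $E_n$}, Duke Math. J. \textbf{79} (1995), 423--485.

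\bibitem{abghr}
M.~Ando, A.~J. Blumberg, D.~Gepner, M.~J. Hopkins, and C.~Rezk,
\emph{Units of ring spectra, orientations, and Thom spectra via rigid
infinite loop space theory}, J. Topol. \textbf{7} (2014), 1077--1117.

\bibitem{ahr}
M.~Ando, M.~J. Hopkins, and C.~Rezk, \emph{Multiplicative orientations of
$KO$-theory and of the spectrum of topological modular forms}, preprint,
2010.

\bibitem{ahs}
M.~Ando, M.~J. Hopkins, and N.~P. Strickland, \emph{The sigma orientation
is an $H_\infty$ map}, Amer. J. Math. \textbf{126} (2004), 247--334.

\bibitem{arone-lesh}
G.~Arone and K.~Lesh, \emph{Filtered spectra arising from permutative
categories}, J. Reine Angew. Math. \textbf{604} (2007), 73--136.

\bibitem{behrens-hopkins}
M.~Behrens and M.~J. Hopkins, \emph{Higher real $K$-theories and
topological automorphic forms}, J. Topol. \textbf{4} (2011), 39--72.

\bibitem{taf}
M.~Behrens and T.~Lawson, \emph{Topological automorphic forms}, Mem. Amer.
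Math. Soc. \textbf{204} (2010), no.~958.

\bibitem{borel}
A.~Borel, \emph{Some finiteness properties of adele groups over number
fields}, Publ. Math. IH\'ES \textbf{16} (1963), 5--30.

\bibitem{bsy}
R.~Burklund, T.~M. Schlank, and A.~Yuan, \emph{The chromatic
Nullstellensatz}, arXiv:2207.09929.

\bibitem{chadwick-mandell}
S.~G. Chadwick and M.~A. Mandell, \emph{$E_n$ genera}, Geom. Topol.
\textbf{19} (2015), 3193--3232.

\bibitem{friedlander}
E.~M. Friedlander, \emph{The stable Adams conjecture}, arXiv:2608.23797.

\bibitem{atypical}
\emph{Highly structured complex orientations are atypically $p$-typical},
arXiv:2612.10553.

\bibitem{hopkins-lawson}
M.~J. Hopkins and T.~Lawson, \emph{Strictly commutative complex
orientation theory}, Math. Z. \textbf{290} (2018), 83--101.

\bibitem{hovey}
M.~Hovey, \emph{$v_n$-elements in ring spectra and applications to bordism
theory}, Duke Math. J. \textbf{88} (1997), 327--356.

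\bibitem{joachim}
M.~Joachim, \emph{Higher coherences for equivariant $K$-theory}, in
Structured ring spectra, London Math. Soc. Lecture Note Ser. 315, 2004,
87--114.

\bibitem{johnson-noel}
N.~Johnson and J.~Noel, \emph{For complex orientations preserving power
operations, $p$-typicality is atypical}, Topology Appl. \textbf{157}
(2010), 2271--2288.

\bibitem{kottwitz}
R.~E. Kottwitz, \emph{Points on some Shimura varieties over finite
fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem{lan-book}
K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura
varieties}, London Math. Soc. Monographs 36, Princeton University Press,
2013.

\bibitem{lan-koecher}
K.-W. Lan, \emph{Higher Koecher's principle}, Math. Res. Lett.
\textbf{23} (2016), 163--199.

\bibitem{lms}
L.~G. Lewis, J.~P. May, and M.~Steinberger, \emph{Equivariant stable
homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

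\bibitem{mst}
I.~Madsen, V.~Snaith, and J.~Tornehave, \emph{Infinite loop maps in
geometric topology}, Math. Proc. Cambridge Philos. Soc. \textbf{81}
(1977), 399--430.

\bibitem{rezk}
C.~Rezk, \emph{Cofreeness of the Lubin--Tate deformation ring},
arXiv:2603.12492.

\bibitem{senger}
A.~Senger, \emph{Obstruction theory and the level $n$ elliptic genus},
arXiv:2203.13743.

\bibitem{zhu}
Y.~Zhu, \emph{Norm coherence for descent of level structures on formal
deformations}, J. Pure Appl. Algebra \textbf{224} (2020), 106382.

\end{thebibliography}

\end{document}
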